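# The tree property everywhere except at double successors of strong limit cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** From an inaccessible limit of supercompact cardinals we construct a model in which every regular cardinal above $\aleph_1$ has the tree property, except the double successors of the fixed points of the aleph function. We also obtain GCH together with the tree property at the successor of every singular cardinal. Finally, we show that the tree property at $\aleph_{\omega+1}$ is consistent with stationary reflection and approachability.

## 1. Introduction

A $\lambda$-tree is a tree of height $\lambda$ whose levels have size less than $\lambda$. A regular cardinal $\lambda$ has the *tree property* if every $\lambda$-tree has a cofinal branch. Magidor asked whether all regular cardinals above $\aleph_1$ can have the tree property simultaneously.

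### Previous results

Mitchell [17] obtained the tree property at $\aleph_2$, Abraham [1] at $\aleph_2$ and $\aleph_3$, and Cummings and Foreman [6] at all $\aleph_n$ with $n\ge2$. Neeman [18] added $\aleph_{\omega+1}$, and Unger [24] reached all regular cardinals in $[\aleph_2,\aleph_{\omega\cdot2})$. The longest known interval is $[\aleph_2,\aleph_{\omega^2+3}]$, with $\aleph_{\omega^2}$ strong limit, due to Cummings, Hayut, Magidor, Neeman, Sinapova and Unger [8].

For successors of singular cardinals, Magidor and Shelah [16] obtained the tree property at $\aleph_{\omega+1}$, and Sinapova [20] reduced the hypothesis. Golshani and Hayut [11] handled a countable segment of such cardinals. Adkisson handled infinitely many cofinalities at once [2] and many segments [3], also for the strong tree property. To my knowledge, no earlier model has the tree property at all successors of singular cardinals, or at uncountably many consecutive regular cardinals.

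Fontanella and Magidor [10] combined the tree property with stationary reflection at $\aleph_{\omega^2+1}$. Whether this is possible at $\aleph_{\omega+1}$ is Question 11.3 of Lambie-Hanson [13]. He also asks there whether, for some singular $\kappa$, the approachability property $\mathrm{AP}_\kappa$ is consistent with the tree property at $\kappa^+$.

### New results

**Theorem 1.** Suppose there is an inaccessible limit of supercompact cardinals. Then there is a model of ZFC in which:

1. The singular strong limit cardinals are exactly the cardinals $\kappa=\aleph_\kappa$, and $2^\kappa=\kappa^+$ for each of them.
2. A regular cardinal $\lambda>\aleph_1$ has the tree property if and only if $\lambda$ is not $\kappa^{++}$ for such a $\kappa$.

In particular, the tree property holds at every regular cardinal from $\aleph_2$ through the successor of the first fixed point of the aleph function.

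**Theorem 2.** Under the same hypothesis, there is a model of ZFC + GCH in which the successor of every singular cardinal has the tree property.

**Theorem 3.** Relative to infinitely many supercompact cardinals, it is consistent that $\aleph_{\omega+1}$ has the tree property, every stationary subset of $\aleph_{\omega+1}$ reflects, and $\mathrm{AP}_{\aleph_\omega}$ holds.

By Specker's theorem [21], $2^\kappa=\kappa^+$ implies that the tree property fails at $\kappa^{++}$. So the exceptions in Theorem 1 are unavoidable under the Singular Cardinals Hypothesis. Unlike [8], we do not violate that hypothesis, and Magidor's full question remains open.

### Method

Our terminology follows the loosely analogous method of traces and fragility used by Benhamou and Sinapova [4], which builds on Poveda, Rinot and Sinapova [19]. They study a stationary set in a forcing extension through its *traces*, which record what the conditions of a better behaved suborder force. Generic supercompactness handles the sets with good traces. The remaining *fragile* sets are destroyed by an iteration.

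We take traces of the ultrafilters that a generic embedding induces on the levels of a $\kappa^+$-tree. A condition that is not fragile yields small traces, and these lead to a branch. Here fragility need not be destroyed: if every condition were fragile, some level of the tree would be too large. The counting argument for this extends the branch lemma of Magidor and Shelah [16].

The forcing in Section 4 follows ideas of [1, 6, 17, 18, 24]. As in [4], we analyze it by passing to a term ordering with a closed quotient.

## 2. Conventions and quoted facts

Forcing notions are preorders with a largest element, and $q\le p$ means that $q$ is stronger. A forcing is *$\tau$-closed* (*$\tau$-directed closed*) if descending sequences of length (directed sets of size) less than $\tau$ have lower bounds. It is *separative* if $q\not\le p$ implies that some extension of $q$ is incompatible with $p$.

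If $\pi:\mathbb Q\to\mathbb P$ is a projection and $G$ is $\mathbb P$-generic, then forcing with $\pi^{-1}[G]$ produces a $\mathbb Q$-generic filter whose image generates $G$.

"Branch" means cofinal branch. Level $\beta$ of $T$ is $T_\beta$, and $t{\restriction}\beta$ is the node of $T_\beta$ below or equal to $t$. For a $\chi^+$-tree we assume $T_\beta\subseteq\{\beta\}\times\chi$.

We use the following facts, in which $\tau$ and $\lambda$ are regular and uncountable.

* **F1** (Easton; see [5]). If $\mathbb C$ is $\tau$-cc and $\mathbb R$ is $\tau$-closed, then $\mathbb C$ is $\tau$-cc in $V^{\mathbb R}$, and $\mathbb R$ adds no ${<}\tau$-sequences of ordinals over $V^{\mathbb C}$.
* **F2** (Unger [23]). If $\mathbb B\times\mathbb B$ is $\lambda$-cc, then $\mathbb B$ adds no new branch to a $\lambda$-tree.
* **F3** (Unger [22]). Suppose $\sigma^+<\lambda\le2^\sigma$, $\mathbb C$ is $\sigma^+$-cc and $\mathbb R$ is $\sigma^+$-closed. Then forcing with $\mathbb R$ over $V^{\mathbb C}$ adds no new branch to a $\lambda$-tree of $V^{\mathbb C}$.
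* **F4** (Kurepa; see [12, §7]). If $\chi^+<\lambda$, then every $\lambda$-tree with levels of size at most $\chi$ has a branch.
* **F5** (Laver [14]). If $\lambda$ is supercompact, there is $\ell_\lambda:\lambda\to V_\lambda$ with the following property. For every set $x$ and cardinal $\Omega$ there is $j:V\to M$ with critical point $\lambda$, $j(\lambda)>\Omega$, ${}^\Omega M\subseteq M$ and $j(\ell_\lambda)(\lambda)=x$.

## 3. Traces and successors of singular cardinals

In this section $\kappa$ is singular, $\rho$ is regular, and $\operatorname{cf}\kappa<\rho<\kappa$. We assume:

$(\dagger)$ There are a limit ordinal $\nu<\rho$ and a set $F\subseteq{}^\nu\kappa$ such that $|F|>\kappa$ and the set $Z=\{f{\restriction}\xi:f\in F,\ \xi<\nu\}$ has size at most $\kappa$.

If $\operatorname{cf}\kappa=\omega$ or $\kappa$ is strong limit, then $F={}^{\operatorname{cf}\kappa}\kappa$ is such a set.

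Let $T$ be a $\kappa^+$-tree and $\mathbb R$ a $\rho$-closed forcing. A *trace system* assigns to each $r\in\mathbb R$ and $\beta<\kappa^+$ a family $\operatorname{Tr}(r,\beta)$ of subsets of $T_\beta$ such that:

* **(T1)** If $r'\le r$, then $\operatorname{Tr}(r,\beta)\subseteq\operatorname{Tr}(r',\beta)$.
* **(T2)** If $X_\xi\in\operatorname{Tr}(r,\beta_\xi)$ and $\beta_\xi\le\beta<\kappa^+$ for all $\xi<\nu$, then some $t\in T_\beta$ satisfies $t{\restriction}\beta_\xi\in X_\xi$ for all $\xi<\nu$.

Call $r$ *fragile* if there are a level $\beta$, conditions $r_i\le r$, and pairwise disjoint sets $X_i\in\operatorname{Tr}(r_i,\beta)$, for $i<\kappa$.

**Lemma 3.1.** In every trace system, some condition is not fragile.

*Proof.* Suppose all conditions are fragile. We choose conditions $r_s$ for $s\in Z\cup F$, descending as $s$ grows. Given $r_s$ with $s\in Z$, choose a level $\beta_s$, conditions $r_{s^\frown i}\le r_s$, and pairwise disjoint sets $X_{s^\frown i}\in\operatorname{Tr}(r_{s^\frown i},\beta_s)$ for $i<\kappa$. At limit lengths take lower bounds.

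Since $|Z|\le\kappa$, some $\beta<\kappa^+$ lies above all the $\beta_s$. For $f\in F$, (T1) and (T2) applied to $r_f$ give $t_f\in T_\beta$ with
$$t_f{\restriction}\beta_{f\restriction\xi}\in X_{f\restriction(\xi+1)}\qquad(\xi<\nu).$$
If $f$ and $g$ first differ at $\xi$, then $t_f$ and $t_g$ have different predecessors on level $\beta_{f\restriction\xi}$. So $|T_\beta|\ge|F|>\kappa$, a contradiction. ∎

The next corollary is essentially the branch lemma of [16].

**Corollary 3.2.** If $T$ has a branch in a $\rho$-closed forcing extension, then $T$ has a branch.

*Proof.* Work below a condition forcing that $\dot b$ is a branch. The families
$$\operatorname{Tr}(r,\beta)=\{X\subseteq T_\beta:r\Vdash\dot b\cap X\ne\emptyset\}$$
form a trace system. Let $r$ be a condition that is not fragile. The nodes that some extension of $r$ forces into $\dot b$ form a subtree of height $\kappa^+$ with levels of size less than $\kappa$. The sizes of its levels are nondecreasing, hence eventually constant. Apply F4. ∎

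**Theorem 3.3.** Let $W$ be a model of ZFC in which $\kappa$ and $\rho$ are as above and $(\dagger)$ holds. Write $\kappa^+$ for $(\kappa^+)^W$. Suppose that for every cardinal $\chi\in[\rho,\kappa)$ there are a regular $\lambda\in(\chi,\kappa)$ and generic extensions $W\subseteq W'\subseteq W''$ such that:

1. $W'$ is an extension of $W$ by a forcing whose square is $\lambda$-cc and which adds no ${<}\rho$-sequences of ordinals.
2. $W''$ is an extension of $W'$ by a forcing $\mathbb R$ that is $\rho$-closed in $W'$.
3. In $W''$ there is an elementary embedding $j:W\to M$, with $M$ transitive, such that
$$\operatorname{crit}j=\lambda,\qquad j{\restriction}\kappa^+\in M,\qquad \sup j[\kappa^+]<j(\kappa^+),\qquad \operatorname{cf}^M(\kappa^+)>\chi.$$

Then $\kappa^+$ has the tree property in $W$.

*Proof.* Let $T\in W$ be a $\kappa^+$-tree. Every such $W'$ preserves $\rho$, $\kappa$, $\kappa^+$ and $(\dagger)$.

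**Step 1.** We find in $W$ a cardinal $\chi_1\in[\rho,\kappa)$ and a sequence $\vec Y=\langle Y_\beta:\beta<\kappa^+\rangle$, with $Y_\beta\subseteq T_\beta$ and $|Y_\beta|\le\chi_1$, such that
$$\text{for all }\alpha<\beta<\kappa^+\text{ there is }y\in Y_\beta\text{ with }y{\restriction}\alpha\in Y_\alpha.\tag{$*$}$$

Apply the hypothesis with $\chi=\rho$. Fix a node $t^*$ of $j(T)$ on level $\sup j[\kappa^+]$, and put
$$\mathcal U_\beta=\{X\in W:X\subseteq T_\beta,\ t^*{\restriction}j(\beta)\in j(X)\}.$$
This is an ultrafilter on $\mathcal P(T_\beta)^W$. If $X\in\mathcal U_\beta$ and $\alpha<\beta$, then the projection $\{t{\restriction}\alpha:t\in X\}$ belongs to $\mathcal U_\alpha$.

In $W$, the level $T_\beta$ is a union of $\operatorname{cf}\kappa<\lambda$ sets of size less than $\kappa$, and one of these is in $\mathcal U_\beta$. So the least $W$-cardinality of a member of $\mathcal U_\beta$ is less than $\kappa$. By projection, it is nondecreasing in $\beta$. These cardinalities are bounded by some infinite $\chi_0<\kappa$, since otherwise $W''$ would contain a cofinal map from $\operatorname{cf}\kappa$ into $\kappa^+$.

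Now work in $W'$, below a condition of $\mathbb R$ that forces all of this. Define
$$\operatorname{Tr}(r,\beta)=\{X\in\mathcal P(T_\beta)^W:r\Vdash X\in\dot{\mathcal U}_\beta\}.$$
(T1) is clear. For (T2), the sequence $\langle(\beta_\xi,X_\xi):\xi<\nu\rangle$ belongs to $W$, and $\nu<\operatorname{crit}j$. In an extension by a generic containing $r$, the node $t^*{\restriction}j(\beta)$ witnesses the conclusion of (T2) for the image of this sequence under $j$. By elementarity there is a witness in $T_\beta$.

By Lemma 3.1, fix a condition $r$ that is not fragile. Given $\beta$, take a maximal family $\mathcal A$ of pairwise disjoint sets of $W$-cardinality at most $\chi_0$, each lying in $\operatorname{Tr}(r',\beta)$ for some $r'\le r$. Then $|\mathcal A|<\kappa$, so $|\bigcup\mathcal A|<\kappa$. By the $\lambda$-cc, there is $Y_\beta\in W$ of size less than $\kappa$ with $\bigcup\mathcal A\subseteq Y_\beta\subseteq T_\beta$.

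We have $Y_\beta\in\operatorname{Tr}(r,\beta)$. Otherwise some $r'\le r$ would force into $\dot{\mathcal U}_\beta$ a particular subset of $T_\beta\setminus Y_\beta$ of size at most $\chi_0$, contradicting the maximality of $\mathcal A$.

There is $\chi_1\in[\lambda,\kappa)$ such that $|Y_\beta|\le\chi_1$ for unboundedly many $\beta$. Replace each other $Y_\alpha$ by a projection of one of these sets. Then $|Y_\beta|\le\chi_1$ and $Y_\beta\in\operatorname{Tr}(r,\beta)$ for every $\beta$. By the $\lambda$-cc we can enlarge the sets, keeping both properties, so that the whole sequence lies in $W$. Now (T2) gives $(*)$.

**Step 2.** Apply the hypothesis afresh over $W$ with $\chi=\chi_1$, obtaining new $W'$, $W''$ and $j:W\to M$. Let $Y^*$ be the term of $j(\vec Y)$ with index $\sup j[\kappa^+]$. It has size at most $\chi_1$ in $M$. For $y\in Y^*$ put
$$E_y=\{\alpha<\kappa^+:y{\restriction}j(\alpha)\in j(\vec Y)_{j(\alpha)}\}.$$
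The family $\langle E_y:y\in Y^*\rangle$ belongs to $M$. It covers $\kappa^+$, by $(*)$ and elementarity. Since $\operatorname{cf}^M(\kappa^+)>\chi_1$, some $E_y$ is unbounded.

As $\chi_1<\operatorname{crit}j$, we have $j(Y_\alpha)=j[Y_\alpha]$. So for $\alpha\in E_y$ there is $x_\alpha\in T_\alpha$ with $j(x_\alpha)=y{\restriction}j(\alpha)$. These nodes are pairwise comparable. Hence $T$ has a branch in $W''$. It has one in $W'$ by Corollary 3.2, and one in $W$ by F2. ∎

**Proof of Theorem 3.** Let $\lambda_0=\omega$, and let $\lambda_1<\lambda_2<\cdots$ be supercompact. Let $W$ be Magidor's model [15], obtained by the full support iteration of the collapses $\operatorname{Col}(\lambda_n,{<}\lambda_{n+1})$. In $W$ we have $\lambda_n=\aleph_n$, the cardinal $\aleph_\omega$ is strong limit, and every stationary subset of $\aleph_{\omega+1}$ reflects. By a theorem of Shelah [9, Corollary 3.41], these facts imply $\mathrm{AP}_{\aleph_\omega}$.

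This model has the following standard generic embeddings [15; 7, §10]. For each $n\ge2$, an $\aleph_{n-1}$-closed forcing over $W$ adds $j:W\to M$ with critical point $\aleph_n$, such that $j{\restriction}\aleph_{\omega+1}\in M$ and $\sup j[\aleph_{\omega+1}]<j(\aleph_{\omega+1})$. (One absorbs the tail of the iteration into $\operatorname{Col}(\lambda_{n-1},{<}j(\lambda_n))$, and then forces with the image of the tail below a master condition.)

By closure, $\aleph_{\omega+1}^W$ has cofinality at least $\aleph_{n-1}$ in that extension, and hence in $M$. So Theorem 3.3 applies with $\rho=\omega_1$ and $W'=W$. ∎

## 4. The forcing

### 4.1. Definition

Let $\theta$ be the least inaccessible limit of supercompact cardinals. Define a continuous sequence $\langle\kappa_i:i<\theta\rangle$, cofinal in $\theta$, by:

* $\kappa_0=\omega$;
* $\kappa_{i+1}=\kappa_i^+$ if $i$ is zero or a limit;
* $\kappa_{i+2}$ is the least supercompact cardinal above $\kappa_{i+1}$.

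We count $0$ as a non-limit ordinal. For limit $\delta<\theta$, the cardinal $\kappa_\delta$ is singular and strong limit. Put $\mathcal R=\{\kappa_i:i\text{ non-limit}\}$. Call $\tau$ *ordinary* if $\tau=\kappa_{i+1}$ for a non-limit $i$. An ordinary cardinal is either $\omega_1$ or supercompact.

For $i<\theta$ with $i<\kappa_i$, define $\sigma_i\in\mathcal R$ by
$$\sigma_i=\begin{cases}\kappa_i&\text{if $i$ is non-limit,}\\ \kappa_{k+2}&\text{if $i$ is a limit and }\kappa_k\le i<\kappa_{k+1}.\end{cases}$$
Then $i<\sigma_i\le\kappa_i$, and $\sigma_i<\kappa_i$ when $i$ is a limit.

The forcing depends on a set $D$. **For Theorem 1, let $D=\{i<\theta:i<\kappa_i\}$. For Theorem 2, let $D=\emptyset$.**

*Block $i$* is the interval $[\kappa_{i+1},\kappa_{i+2})$. Let $\Gamma$ be the union of the blocks. Each coordinate $\alpha\in\Gamma$ has a *degree* $d(\alpha)\in\mathcal R$, a *memory* $m(\alpha)\le\alpha$, and a $\mathbb P_{m(\alpha)}$-name $\dot{\mathbb Q}_\alpha$. These are defined by recursion, together with the posets below. Let $\alpha$ be in block $i$, and write $\mu=\kappa_{i+1}$ and $\lambda=\kappa_{i+2}$.

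* If $i\in D$ and $\alpha$ is odd, then $\alpha$ is a *Cohen coordinate*. Put $d(\alpha)=m(\alpha)=\sigma_i$, and let $\dot{\mathbb Q}_\alpha$ name $({}^{<\sigma_i}2,\supseteq)$.
* Otherwise $\alpha$ is a *main coordinate*. Put $d(\alpha)=\mu$ and $m(\alpha)=\alpha$. If $\alpha$ is inaccessible and $\ell_\lambda(\alpha)$ is a $\mathbb P_\alpha$-name for a separative $\mu$-directed closed forcing, let $\dot{\mathbb Q}_\alpha=\ell_\lambda(\alpha)$. If not, let $\dot{\mathbb Q}_\alpha$ name $({}^{<\mu}\alpha,\supseteq)$.

For use in proofs, we also fix for each $\sigma\in\mathcal R$ a proper class of *spare* Cohen coordinates above $\theta$. They have degree and memory $\sigma$, and iterand ${}^{<\sigma}2$.

Let $\mathcal N_\alpha$ contain one name of least rank from each class, under forced equality, of $\mathbb P_{m(\alpha)}$-names for members of $\dot{\mathbb Q}_\alpha$. We use the same set for Cohen coordinates of equal degree, and tacitly replace names by their representatives.

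A set $I$ of coordinates is *hereditary* if $\Gamma\cap m(\alpha)\subseteq I$ for all $\alpha\in I$. A *support* is a set of coordinates that has fewer than $\sigma$ members of degree $\sigma$, for each $\sigma\in\mathcal R$.

For hereditary $I$, the poset $\mathbb P_I$ consists of the functions $p$ whose domain is a support contained in $I$, with $p(\alpha)\in\mathcal N_\alpha$. Missing values are read as the trivial condition. The order is
$$q\le p\iff q{\restriction}m(\alpha)\Vdash q(\alpha)\le p(\alpha)\ \text{ for all }\alpha\in I.$$
Write $\mathbb P_\gamma$ for $\mathbb P_{\Gamma\cap\gamma}$. **The final forcing is $\mathbb P_\theta$.** By induction, $\mathbb P_\alpha,\mathcal N_\alpha\in V_\lambda$ whenever $\alpha<\lambda=\kappa_{i+2}$.

Let $K\subseteq I$ be hereditary. As for any iteration, restriction to $K$ is a projection. We write $G_K$ or $G_\gamma$ for induced generics. The quotient $\mathbb P_{I/K}$ consists of the ground model conditions with domain in $I\setminus K$, where $q\le p$ iff $g\cup q\le g\cup p$ for some $g\in G_K$.

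Suppose $X=I\setminus K$ consists of Cohen coordinates $\alpha$ with $\Gamma\cap m(\alpha)\subseteq K$. Then we denote the quotient by $\mathbb A_X$. It is ordered coordinatewise by the values of the names. Hence it is unchanged by relabellings of $X$ that preserve degrees, and $\mathbb A_{X\cup X'}\cong\mathbb A_X\times\mathbb A_{X'}$ for disjoint $X$ and $X'$.

Finally, put
$$I(\tau)=\{\alpha\in I:d(\alpha)<\tau\}.$$
This set is hereditary when $I$ is, because coordinates below $m(\alpha)$ have degree at most $d(\alpha)$.

Each $\dot{\mathbb Q}_\alpha$ is forced to be separative and $d(\alpha)$-directed closed. This requires that $\mathbb P_{m(\alpha)}$ preserve the regularity of $d(\alpha)$. That follows inductively from Lemma 4.2(c) below, whose proof for $\mathbb P_{m(\alpha)}$ uses only earlier iterands.

### 4.2. Term orderings

An extension has *$\rho$-covering* if each of its sets of ordinals of size less than $\rho$ is contained in a set of $V$ of size less than $\rho$.

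Let $K\subseteq I$ be hereditary and let $H=I\setminus K$. Suppose $\Gamma\cap\gamma\subseteq K$ and $m(\alpha)\ge\gamma$ for all $\alpha\in H$. In $V[G_\gamma]$, let $\mathbb T(H,\gamma)$ consist of the ground model conditions with domain in $H$, ordered by
$$v\le_{\mathbb T}u\iff\exists g\in G_\gamma\ \forall\alpha\in H\ \ g\Vdash_{\mathbb P_{m(\alpha)}}v(\alpha)\le u(\alpha).$$

**Lemma 4.1.** Let $\mathbb T=\mathbb T(H,\gamma)$.

(a) In $V[G_K]$, the identity is a projection from $\mathbb T$ to $\mathbb P_{I/K}$.

(b) $\mathbb T$ is separative.

(c) Suppose $\rho\in\mathcal R$, all degrees in $H$ are at least $\rho$, and $V[G_\gamma]$ has $\rho$-covering. Then $\mathbb T$ is $\rho$-directed closed in $V[G_\gamma]$.

*Proof.* (a) The identity is order preserving. Suppose $g\cup q\le g\cup u$ with $g\in G_K$. For $\alpha\in\operatorname{dom}q\cup\operatorname{dom}u$, let $v(\alpha)$ name $q(\alpha)$ if $q(\alpha)\le u(\alpha)$, and $u(\alpha)$ otherwise. Then $v\le_{\mathbb T}u$. Induction on the coordinates gives $g\cup v\le g\cup q$.

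(b) Suppose that for each $\alpha$ some member of $G_\gamma$ forces $v(\alpha)\le u(\alpha)$. A condition $g\in G_\gamma$ that forces this statement witnesses $v\le_{\mathbb T}u$.

So if $v\not\le_{\mathbb T}u$, there is an $\alpha$ such that no member of $G_\gamma$ forces $v(\alpha)\le u(\alpha)$. Replace $v(\alpha)$ by a name for an extension of it that is incompatible with $u(\alpha)$ whenever $v(\alpha)\not\le u(\alpha)$. The result extends $v$ and is incompatible with $u$ in $\mathbb T$.

(c) Let $E\subseteq\mathbb T$ be directed and of size less than $\rho$. By covering, $E$ is contained in a ground model family of fewer than $\rho$ conditions of $\mathbb T$. The union $Y$ of their domains is a support.

Fix a name $\dot E$ and a condition $g\in G_\gamma$ forcing that $\dot E$ is directed and of size less than $\rho$. For $\alpha\in Y$, let $\dot E(\alpha)$ be the $\mathbb P_{m(\alpha)}$-name for the set of values of the names $u(\alpha)$ with $u\in\dot E$. Then $g$ forces that $\dot E(\alpha)$ is directed and of size less than $d(\alpha)$. Let $v(\alpha)$ name a lower bound of it, if one exists. For $u\in E$, any extension of $g$ in $G_\gamma$ that forces $u\in\dot E$ witnesses $v\le_{\mathbb T}u$. ∎

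**Lemma 4.2.** Let $I$ be hereditary, let $G$ be $\mathbb P_I$-generic, and let $\tau$ be ordinary.

(a) $\mathbb P_{I(\tau)}$ is $\tau$-cc, and every ${<}\tau$-sequence of ordinals in $V[G]$ lies in $V[G_{I(\tau)}]$.

(b) Let $X$ be a set of Cohen coordinates outside $I$, with $d(\alpha)<\tau$ and $\Gamma\cap m(\alpha)\subseteq I$ for all $\alpha\in X$. Then $\mathbb A_X$ and its square are $\tau$-cc in $V[G]$.

(c) For every $\rho\in\mathcal R$, the model $V[G]$ has $\rho$-covering. In particular, $\rho$ remains regular.

*Proof.* Put $K=I(\tau)$.

(a) If $\tau=\omega_1$, then $\mathbb P_K$ is a finite support product of countable posets. Otherwise $\tau=\kappa_{i+2}$ is inaccessible, domains have size at most $\kappa_{i+1}$, and $|\mathcal N_\alpha|<\tau$ for $\alpha\in K$. Conditions that agree on their common domain are compatible. In both cases the $\Delta$-system lemma gives the $\tau$-cc.

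By Lemma 4.1, $\mathbb T(I\setminus K,0)$ is $\tau$-closed in $V$. In a further extension it has a generic $U$ over $V[G_K]$ with $V[G]\subseteq V[G_K][U]$. Apply F1.

(b) By (a), $\mathbb P_{K\cup X}\simeq\mathbb P_K*\dot{\mathbb A}_X$ is $\tau$-cc. By F1 it remains so in $V[U]$. Hence $\mathbb A_X$ is $\tau$-cc in $V[U][G_K]$, and therefore in $V[G]$. For the square, add a spare copy of $X$.

(c) This is trivial for $\rho=\omega$, and follows from (a) for ordinary $\rho$. Let $\rho=\kappa^+$, where $\kappa=\kappa_\delta$ and $\delta$ is a limit. A set of size at most $\kappa$ is a union of fewer than $\kappa$ sets of size less than $\kappa$. Using ordinary cardinals below $\kappa$, cover each piece by a ground model set of size less than $\kappa$. Then cover the family of these covers by a ground model family of fewer than $\kappa$ such sets. Its union has size at most $\kappa$ in $V$. ∎

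The main coordinates of block $i$ collapse all cardinals strictly between $\kappa_{i+1}$ and $\kappa_{i+2}$. So if $I\supseteq\Gamma\cap\kappa_{i+2}$, then in $V[G]$,
$$\kappa_k=\aleph_k\ \text{ for }k\le i+2,\qquad\text{and}\qquad 2^{\sigma_i}\ge\kappa_{i+2}\ \text{ if }i\in D.\tag{1}$$
The inequality holds because the Cohen coordinates of block $i$ add distinct subsets of $\sigma_i$.

## 5. Generic embeddings

Fix $i<\theta$, and put $\mu=\kappa_{i+1}$ and $\lambda=\kappa_{i+2}$. Let $I\supseteq\Gamma\cap\lambda$ be hereditary, let $G$ be $\mathbb P_I$-generic, and let $W=V[G]$. Put
$$H=I\setminus I(\lambda),\qquad L=I(\lambda)\setminus\lambda,\qquad\mathbb T=\mathbb T(H,\lambda).$$

The members of $L$ are Cohen coordinates of degree at most $\mu$. So $V[G_{I(\lambda)}]=V[G_\lambda][A]$, where $A$ is $\mathbb A_L$-generic. By Lemmas 4.1 and 4.2, $\mathbb T$ is separative and $\lambda$-directed closed in $V[G_\lambda]$.

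Let $\mathbb S=\mathbb T\cap G$, with the order of $\mathbb T$. This is the quotient for the projection of Lemma 4.1(a). Thus, if $U$ is $\mathbb S$-generic over $W$, then $A\times U$ is $\mathbb A_L\times\mathbb T$-generic over $V[G_\lambda]$, and $W[U]=V[G_\lambda][A][U]$.

**Lemma 5.1.** If $\rho\le\mu$ is ordinary and all degrees in $L$ are at least $\rho$, then $\mathbb S$ is $\rho$-closed in $W$.

*Proof.* Let $E\subseteq\mathbb S$ be a chain of size less than $\rho$. Since $I(\rho)\subseteq\lambda$, Lemma 4.2(a) gives $E\in V[G_\lambda]$. Choose a $\mathbb P_\lambda$-name $\dot E$ and a support $Y\subseteq H$ as in the proof of Lemma 4.1(c). Take $p\in G$ forcing $\dot E\subseteq\dot G$, such that $p{\restriction}\lambda$ forces that $\dot E$ is a chain of size less than $\rho$ with all domains contained in $Y$.

Let $q\le p$ and $\alpha\in Y$. We claim that $q{\restriction}m(\alpha)$ forces $q(\alpha)$ to be a lower bound of $\dot E(\alpha)$. If not, separativity gives $r\le q{\restriction}m(\alpha)$, a condition $u$, and $s\in\mathcal N_\alpha$ with
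$$r\Vdash u\in\dot E,\quad s\le q(\alpha),\quad s\perp u(\alpha).$$
In $q$, replace $q{\restriction}m(\alpha)$ by $r$ and $q(\alpha)$ by $s$. This extension of $q$ forces $u\in\dot G$ but is incompatible with $u$, which is impossible.

Define $v$ with domain $Y$ as follows. Let $v(\alpha)$ name $q(\alpha)$ if that is a lower bound of $\dot E(\alpha)$, and otherwise some lower bound, if one exists. By the claim, $q\le v$, so $q\Vdash v\in\dot G$. As in Lemma 4.1(c), $q$ also forces that $v$ is a $\le_{\mathbb T}$-lower bound of $\dot E$. Since $q\le p$ was arbitrary, $E$ has a lower bound in $\mathbb S$. ∎

### Lifting an embedding

Assume now that $I\subseteq\Gamma$. By F5, choose $j:V\to M$ with critical point $\lambda$ such that $j(\lambda)>2^\theta$, the model $M$ is closed under $2^\theta$-sequences, and $j(\ell_\lambda)(\lambda)=\dot{\mathbb T}$.

In $M$, the last block of $j(\mathbb P_\lambda)$ is $[\mu,j(\lambda))$. The ordinal $\lambda$ is a main coordinate of this block, and the restriction of $j(\mathbb P_\lambda)$ to $\lambda+1$ is $\mathbb P_\lambda*\dot{\mathbb T}$. Let $L'$ and $H'$ be the sets of its Cohen and main coordinates, respectively, in $(\lambda,j(\lambda))$.

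Let $X=X_1\cup X_2$ be a disjoint union of sets of spare coordinates, where $X_1$ copies $L'$ and $X_2$ copies $j(L)\setminus j[L]$, preserving degrees. All these degrees are at most $\mu$. By the closure of $M$, the corresponding Cohen posets are the same whether computed over $V$ or over $M$.

Force over $W$ in four steps.

1. Add an $\mathbb A_X$-generic $B=B_1\times B_2$.

2. Add an $\mathbb S$-generic $U$.

3. Add a generic $U'$ for $\mathbb T'=\mathbb T(H',\lambda+1)$, computed in $M[G_\lambda][U]$. This poset is $\mu$-closed there, by Lemmas 4.1 and 4.2 applied in $M$.

   By the product lemma, $A\times B_1\times B_2\times U'$ is generic over $V[G_\lambda][U]$. By Lemma 4.1(a) in $M$, the filter $G_\lambda*U*(B_1\times U')$ induces a $j(\mathbb P_\lambda)$-generic $G^*$. As $j$ fixes $\mathbb P_\lambda$ pointwise, it lifts to $V[G_\lambda]\to M[G^*]$.

   For $p\in\mathbb A_L$, the condition $j(p)$ is the copy of $p$ on $j[\operatorname{dom}p]$. So $A\times B_2$ gives a $j(\mathbb A_L)$-generic $A^*\supseteq j[A]$ over $M[G^*]$, and $j$ lifts to $V[G_\lambda][A]\to M[G^*][A^*]$.

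4. The set $j[U]$ belongs to $M[G^*]$. It is a directed subset of $j(\mathbb T)$ of size less than $j(\lambda)$, so it has a lower bound. Let $\mathbb J$ be $j(\mathbb T)$ below that bound, and force with $\mathbb J$.

Now $j$ lifts to $V[G_\lambda][A][U]$. Restricting it to $W$ gives an elementary embedding
$$j:W\to M^*=M[j(G)].$$

**Lemma 5.2.** This construction has the following properties.

(a) The square of $\mathbb A_X$ is $\lambda$-cc in $W$. Every degree in $X$ occurs in block $i$ or in $L$.

(b) If $\Lambda\in[\lambda,\theta)$ is regular in $V$, then $j{\restriction}\Lambda\in M^*$, $\sup j[\Lambda]<j(\Lambda)$, and $\operatorname{cf}^{M^*}(\Lambda)\ge\mu$.

(c) Every subset of $\lambda$ in $M^*$ lies in $W[B][U][U']$.

(d) Let $\rho\le\mu$. Then $\mathbb T'$ is $\rho$-closed in any outer model of $M[G_\lambda][U]$ whose ${<}\rho$-sequences of ordinals all lie in $V[G_\lambda]$. The same holds for $\mathbb J$ and outer models of $M[G^*]$.

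*Proof.* (a) The first statement is Lemma 4.2(b). For the second, the set of degrees in $L$ is bounded in $\lambda$, so $j$ fixes it.

(b) The first two statements follow from the closure of $M$ and from $j(\lambda)>\Lambda$. The third holds because $M^*$ has $\mu$-covering over $M$, by Lemma 4.2(c) in $M$.

(c) By Lemma 4.2(a) in $M$, with $\tau=j(\lambda)$, such a set lies in $M[G^*][A^*]$.

(d) Since $\mathbb P_\lambda$ is $\lambda$-cc, the ${<}\rho$-sequences of ordinals of $V[G_\lambda]$ lie in $M[G_\lambda]$. So a descending sequence of length less than $\rho$ belongs to $M[G_\lambda][U]$ in the first case and to $M[G^*]$ in the second. There it has a lower bound. ∎

## 6. Proofs of Theorems 1 and 2

Let $G$ be $\mathbb P_\theta$-generic. By (1), $\kappa_i=\aleph_i$ in $V[G]$ for all $i<\theta$. So the regular cardinals of $V[G]$ in $(\aleph_1,\theta)$ are the cardinals $\kappa_{\delta+1}$ for limit $\delta$, and the cardinals $\kappa_{i+2}$.

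**Proposition 6.1.** For either choice of $D$ and every limit $\delta<\theta$, the cardinal $\kappa_{\delta+1}$ has the tree property in $V[G]$.

*Proof.* Put $\kappa=\kappa_\delta$ and $\nu=\operatorname{cf}^V\kappa$, so $\nu\le\delta$ and $\nu<\kappa$. Choose $k<\delta$ with $\kappa_k\le\nu<\kappa_{k+1}$. Since $\nu$ is regular in $V$, the index $k$ is non-limit. Hence $\rho=\kappa_{k+1}$ is ordinary. Since $\kappa$ is strong limit in $V$ and $\kappa^+$ is preserved, $F=({}^\nu\kappa)^V$ witnesses $(\dagger)$ in $W=V[G]$.

Put $i_0=1$ if $k=0$, and $i_0=\max(k+1,\kappa_{k-1})$ otherwise. Then $i_0<\delta$, because in the second case $\kappa_{k-1}<\nu\le\delta$. By the definition of $\sigma_i$,
$$\text{every coordinate in a block }i\ge i_0\text{ has degree at least }\rho.\tag{2}$$

Given $\chi\in[\rho,\kappa)$, choose $i\in[i_0,\delta)$ with $\mu=\kappa_{i+1}>\chi$. Apply Section 5 with $\lambda=\kappa_{i+2}$ and $I=\Gamma$, and let $W'=W[B]$.

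By (2) and Lemma 5.2(a), all degrees in $L\cup X$ are at least $\rho$. The model $W'$ is a $\mathbb P_{\Gamma\cup X}$-extension of $V$, and $(\Gamma\cup X)(\rho)\subseteq\lambda$. By Lemma 4.2(a), all its ${<}\rho$-sequences of ordinals lie in $V[G_\lambda]$. Together with Lemma 5.2(a), this gives hypothesis 1 of Theorem 3.3.

By Lemma 5.1, $\mathbb S$ is $\rho$-closed in $W$, and hence in $W'$. By Lemma 5.2(d), $\mathbb T'$ is then $\rho$-closed in $W'[U]$, and in turn $\mathbb J$ is $\rho$-closed in $W'[U][U']$. So $\mathbb S*\dot{\mathbb T}'*\dot{\mathbb J}$ is $\rho$-closed in $W'$. This is hypothesis 2.

Hypothesis 3 follows from Lemma 5.2(b) with $\Lambda=\kappa^+$. ∎

**Proposition 6.2.** If $i\in D$, then $\lambda=\kappa_{i+2}$ has the tree property in $V[G]$.

*Proof.* Put $\mu=\kappa_{i+1}$, $\lambda'=\kappa_{i+3}$ and $\sigma=\sigma_i$. Let $\tau$ be the next member of $\mathcal R$ after $\sigma$. Then $\tau$ is ordinary and $\tau\le\mu$.

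Let $T$ be a $\lambda$-tree in $V[G]$. By Lemma 4.2(a), $T$ belongs to $W=V[G_I]$, where $I=\Gamma(\lambda')$. Apply Section 5 to this $I$. The first $\lambda$ levels of $j(T)$ form $T$, so a node on level $\lambda$ determines a branch $b\in M^*$ through $T$. By Lemma 5.2(c),
$$b\in W[B][U][U'].$$

Let $C$ be the set of coordinates in $L\cup X$ of degree less than $\tau$, and put $J=(I\cup X)\setminus C$. All degrees in block $i+1$ are at least $\mu$, so $C\cap\lambda'=\emptyset$. All coordinates in $I\cup X$ have memory less than $\lambda'$. Hence $J$ is hereditary and contains $\Gamma\cap\lambda'$.

Let $N$ be the $\mathbb P_J$-extension of $V$ induced by $G_I*B$. Then $W[B]$ is an $\mathbb A_C$-extension of $N$. The following hold in $N$.

* We have $\tau=\sigma^+<\lambda\le2^\sigma$, by (1).
* The poset $\mathbb A_C$ is $\tau$-cc, by Lemma 4.2(b).
* The poset $\mathbb S$ belongs to $N$ and is $\tau$-closed. Indeed, $J$ and $I$ have the same coordinates of degree at least $\lambda$, so they determine the same $\mathbb T$ and $\mathbb S$. Lemma 5.1 applies to $J$ with $\rho=\tau$.
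* The poset $\mathbb S*\dot{\mathbb T}'$ is $\tau$-closed. Indeed, $J(\tau)\subseteq\lambda$, so all ${<}\tau$-sequences of ordinals of $N$, and hence of $N[U]$, lie in $V[G_\lambda]$. Lemma 5.2(d) applies.

Apply F3 in $N$, with $\mathbb C=\mathbb A_C$ and $\mathbb R=\mathbb S*\dot{\mathbb T}'$. It gives $b\in W[B]$. By Lemma 5.2(a) and F2, $b\in W$. ∎

### Cardinal arithmetic

All degrees in block $i$ exceed $i$. So for ordinary $\tau$ we have $\Gamma(\tau)\subseteq\kappa_\tau$, and $|\mathbb P_{\Gamma(\tau)}|<\kappa_{\tau+2}$. By Lemma 4.2(a),
$$V[G]\models 2^\chi\le\kappa_{\tau+2}\quad\text{for all }\chi<\tau.\tag{3}$$
Thus $\theta$ remains strong limit, and it remains regular by covering. Hence $(V_\theta)^{V[G]}$ is a model of ZFC. It agrees with $V[G]$ about cardinal arithmetic and the tree property below $\theta$. This is our final model.

We need one more observation. Let $\kappa=\kappa_\delta$, with $\delta$ a limit. Suppose that $\kappa$ is strong limit in $V[G]$, and that $|\mathbb P_{\Gamma(\tau)}|<\kappa$ for all ordinary $\tau<\kappa$. Then
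$$V[G]\models2^\kappa=\kappa^+.\tag{4}$$
To see this, note that $2^\kappa=\kappa^{\operatorname{cf}\kappa}$. By Lemma 4.2(a), all functions from $\operatorname{cf}\kappa$ to $\kappa$ lie in a single extension of $V$ by a poset of size less than $\kappa$. So their number is at most the cardinality of $(2^\kappa)^V$, an ordinal below $\kappa_{\delta+2}=(\kappa^{++})^{V[G]}$.

**Proof of Theorem 1.** Let $D=\{i<\theta:i<\kappa_i\}$, and let $\delta<\theta$ be a limit ordinal.

If $\delta<\kappa_\delta$, then $\sigma_\delta<\kappa_\delta<2^{\sigma_\delta}$ by (1). So $\kappa_\delta$ is not strong limit.

If $\delta=\kappa_\delta$, then $\kappa_{\tau+2}<\kappa_\delta$ for every ordinary $\tau<\kappa_\delta$. By (3), $\kappa_\delta$ is strong limit. By (4), $2^{\kappa_\delta}=\kappa_\delta^+$, so the tree property fails at $\kappa_{\delta+2}$ by Specker's theorem.

All other regular cardinals in $(\aleph_1,\theta)$ have the tree property, by Propositions 6.1 and 6.2. ∎

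**Proof of Theorem 2.** Let $D=\emptyset$. Proposition 6.1 gives the tree property at the successor of every singular cardinal below $\theta$. It remains to check GCH.

Since $\Gamma(\omega_1)=\emptyset$, no reals are added. As $(2^\omega)^V<\kappa_2$, CH holds.

For $\lambda=\kappa_{i+2}$ we have $\Gamma(\lambda)=\Gamma\cap\lambda$. So every subset of $\kappa_{i+1}$ lies in the extension by $\mathbb P_\lambda$, which is $\lambda$-cc and has size $\lambda$. Hence $2^{\kappa_{i+1}}=\kappa_{i+2}$.

Consequently every singular $\kappa_\delta$ is strong limit, and (4) applies to it. ∎

## References

1. U. Abraham, Aronszajn trees on $\aleph_2$ and $\aleph_3$, *Ann. Pure Appl. Logic* 24 (1983).
2. W. Adkisson, Tree properties at successors of singulars of many cofinalities, arXiv:2502.01762.
3. W. Adkisson, Strong tree properties along many segments of successors of singulars, arXiv:2608.07689.
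4. T. Benhamou and D. Sinapova, Stationary reflection and the failure of SCH at $\aleph_{\omega_1}$, arXiv:2411.09048.
5. J. Cummings, Iterated forcing and elementary embeddings, in *Handbook of Set Theory*, Springer, 2010.
6. J. Cummings and M. Foreman, The tree property, *Adv. Math.* 133 (1998).
7. J. Cummings, M. Foreman and M. Magidor, Squares, scales and stationary reflection, *J. Math. Log.* 1 (2001).
8. J. Cummings, Y. Hayut, M. Magidor, I. Neeman, D. Sinapova and S. Unger, The tree property on long intervals of regular cardinals, arXiv:2505.08118.
9. T. Eisworth, Successors of singular cardinals, in *Handbook of Set Theory*, Springer, 2010.
10. L. Fontanella and M. Magidor, Reflection of stationary sets and the tree property at the successor of a singular cardinal, *J. Symb. Log.* 82 (2017).
11. M. Golshani and Y. Hayut, The tree property on a countable segment of successors of singular cardinals, *Fund. Math.* 240 (2018).
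12. A. Kanamori, *The Higher Infinite*, 2nd ed., Springer, 2003.
13. C. Lambie-Hanson, Squares and narrow systems, *J. Symb. Log.* 82 (2017). Numbering as in arXiv:1510.04067.
14. R. Laver, Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing, *Israel J. Math.* 29 (1978).
15. M. Magidor, Reflecting stationary sets, *J. Symb. Log.* 47 (1982).
16. M. Magidor and S. Shelah, The tree property at successors of singular cardinals, *Arch. Math. Logic* 35 (1996).
17. W. Mitchell, Aronszajn trees and the independence of the transfer property, *Ann. Math. Logic* 5 (1972).
18. I. Neeman, The tree property up to $\aleph_{\omega+1}$, *J. Symb. Log.* 79 (2014).
19. A. Poveda, A. Rinot and D. Sinapova, Sigma-Prikry forcing III: down to $\aleph_\omega$, *Adv. Math.* 435 (2023).
20. D. Sinapova, The tree property at $\aleph_{\omega+1}$, *J. Symb. Log.* 77 (2012).
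21. E. Specker, Sur un problème de Sikorski, *Colloq. Math.* 2 (1949).
22. S. Unger, Fragility and indestructibility of the tree property, *Arch. Math. Logic* 51 (2012).
23. S. Unger, Aronszajn trees and the successors of a singular cardinal, *Arch. Math. Logic* 52 (2013).
24. S. Unger, The tree property below $\aleph_{\omega\cdot2}$, *Ann. Pure Appl. Logic* 167 (2016).
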